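\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{enumerate}
\usepackage{hyperref}

\declaretheorem[name=Theorem,numberwithin=section]{thm}
\declaretheorem[name=Lemma,numberlike=thm]{lem}
\declaretheorem[name=Corollary,numberlike=thm]{cor}
\declaretheorem[name=Proposition,numberlike=thm]{prop}
\declaretheorem[name=Definition,numberlike=thm,style=definition]{defi}
\declaretheorem[name=Example,numberlike=thm,style=remark]{ex}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Str}{\mathrm{S}}
\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\cpt}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\id}{\operatorname{id}}
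\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SL}{\mathrm{SL}}

\title[Secondary invariants and uniform contractibility]{Stability of secondary index invariants and uniformly contractible manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which complete spin manifolds $Y$ have the property that taking the product with $Y$ is injective on secondary index invariants of positive scalar curvature metrics.
We prove injectivity whenever the fundamental class of $Y$ is detected at every scale by a slowly varying $\K$-theory class.
This covers all stably hyperspherical manifolds, and it strictly extends the injectivity statements of Zeidler for hypereuclidean manifolds and of Engel--Wulff--Zeidler for Higson-essential manifolds.

We then determine whether uniform contractibility of $Y$ is sufficient.
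It is in dimensions at most two, and it is not in any higher dimension.
For every $q\geq3$ we construct a uniformly contractible metric of bounded geometry on $\R^q$ whose Roe algebra has vanishing $\K$-theory, and such that the product with it erases all secondary information.
This disproves Gromov's conjecture that uniformly contractible manifolds of bounded geometry are hyperspherical, also in its rational and stable forms.
\end{abstract}

\maketitle

\section{Introduction}
Consider a complete spin manifold $X$ on which a countable group $\Gamma$ acts freely and properly, preserving the metric and the spin structure.
If the metric $g$ has uniformly positive scalar curvature (``upsc''), it has a higher $\rho$-invariant $\rho^\Gamma(g)$ in the analytic structure group of Higson and Roe.
Zeidler~\cite{Zei} extended this to metrics which have upsc only outside a closed invariant subset $Z$.
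His partial secondary invariant, which we write as $\rho_Z^\Gamma(g)$, is an obstruction to concordance relative to $Z$.
It lies in the $\K$-theory of a localization algebra,
\[
 \Str^\Gamma_*(X;Z):=\K_*\bigl(\Cs_{L,Z}(X)^\Gamma\bigr).
\]
This group is defined for every proper metric space $X$.
It is the structure group for $Z=\emptyset$ and equivariant $\K$-homology for $Z=X$.

Let $(Y,g_Y)$ be a complete spin manifold of dimension $q$ with a free and proper action of a group $\Lambda$, and let $[Y]$ be its fundamental class.
By the product formula \cite[Theorem~4.14]{Zei}, passing from $g$ to $g\oplus g_Y$ acts on secondary invariants by the map
\begin{equation}\label{eq:product}
 \Str_*^\Gamma(X;Z)\to\Str_{*+q}^{\Gamma\times\Lambda}(X\times Y;Z\times Y),\qquad x\mapsto x\boxtimes[Y],
\end{equation}
provided that $g\oplus g_Y$ has upsc outside $Z\times Y$.
To distinguish metrics on products one needs \eqref{eq:product} to be injective.

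Zeidler proved split-injectivity if $Y\times\R^k$ admits a proper Lipschitz map of degree one to $\R^{q+k}$ for some $k$ \cite[Corollary~5.8]{Zei}.
By a theorem of Dranishnikov~\cite{Dra06}, this applies to universal coverings of closed aspherical manifolds whose fundamental group has finite asymptotic dimension.
The best later result we know is due to Engel, Wulff and Zeidler \cite[Theorem~1.5]{EWZ}.
They work in complex $\K$-theory, with $Z=\emptyset$ and $Y$ of bounded geometry.
They prove split-injectivity if $Y$ is \emph{Higson-essential}, that is, if $[Y]$ pairs to $1$ with a class coming from the stable Higson corona.
This includes the aspherical manifolds whose fundamental group embeds coarsely into Hilbert space.

These results suggest that uniform contractibility alone might suffice.
Here $Y$ is \emph{uniformly contractible} if for each $r$ there is $R$ such that every $r$-ball is null-homotopic in the concentric $R$-ball.
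The same is suggested by a conjecture going back to Gromov~\cite{Gro86}.
We call $Y$ \emph{hyperspherical} if for each $\varepsilon>0$ there is an $\varepsilon$-Lipschitz map $Y\to S^q$ of degree one which is constant outside a compact set.
We add ``rationally'' if any non-zero degree is allowed, and ``stably'' if the condition holds for some $Y\times\R^k$.
Hypereuclidean manifolds are hyperspherical.
The conjecture says that uniformly contractible manifolds of bounded geometry are at least rationally hyperspherical; see \cite[\S8]{Dra00} and \cite[Problem~1]{Dra99}.

\subsection*{Main results}
Our first theorem replaces the single class at infinity used in~\cite{EWZ} by a sequence of compactly supported classes which vary more and more slowly and need not be related to each other.
If such a sequence detects $[Y]$, we call $Y$ \emph{asymptotically essential} (Definition~\ref{def:essential}).
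Both real and complex $\K$-theory are allowed.

\begin{restatable*}{thm}{thmInjective}\label{thm:injective}
Suppose that $Y\times\R^k$ is asymptotically essential for some $k\geq0$.
Then \eqref{eq:product} is injective for all $X$, $\Gamma$ and $Z$.
The hypothesis holds if $Y$ is stably hyperspherical.
In complex $\K$-theory it also holds if $Y$ has bounded geometry and is Higson-essential.
Under the rational versions of these hypotheses, the kernel of \eqref{eq:product} is torsion.
\end{restatable*}

The extension is strict.
Example~\ref{ex:balloons} is a hyperspherical manifold of bounded geometry which is not even rationally Higson-essential.
For closed manifolds we obtain the following version of \cite[Corollary~6.10]{Zei}, in which $N$ need not be aspherical.
It concerns the invariants $\rho^u(g)$ in the universal structure group of a group.

\begin{restatable*}{cor}{corClosed}\label{cor:closed}
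For $i=0,1$, let $M_i$ be a closed spin manifold with a map $u_i\colon M_i\to\mathrm B\Gamma$ and a metric $g_i$ of positive scalar curvature, and suppose that $\rho^{u_0}(g_0)\neq\rho^{u_1}(g_1)$.
Let $N$ be a closed connected spin manifold with stably hyperspherical universal covering, classified by $v\colon N\to\mathrm B\pi_1N$.
If both metrics $g_i\oplus g_N$ have positive scalar curvature, then
$\rho^{u_0\times v}(g_0\oplus g_N)\neq\rho^{u_1\times v}(g_1\oplus g_N)$.
\end{restatable*}

Our second and principal result shows that a largeness hypothesis of this kind cannot be replaced by uniform contractibility.
Bounded geometry means that the injectivity radius is positive and that the curvature and each of its covariant derivatives is bounded.

\begin{restatable*}{thm}{thmCounter}\label{thm:counter}
For every $q\geq3$ there is a complete, uniformly contractible Riemannian manifold $Y$ of bounded geometry, diffeomorphic to $\R^q$, such that
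\[
 \K_*\bigl(\Cs(X\times Y)^\Gamma\bigr)=0
\]
for every proper metric space $X$ with a free and proper isometric $\Gamma$-action.
In particular, the coarse index of the Dirac operator of $Y$ vanishes, and $Y$ is not rationally stably hyperspherical.
\end{restatable*}

Together, the two theorems settle the stability problem for uniformly contractible manifolds in all dimensions.

\begin{restatable*}{cor}{corThreshold}\label{cor:threshold}
\leavevmode
\begin{enumerate}[\upshape(i)]
\item If $Y$ is complete and uniformly contractible of dimension $q\leq2$, then \eqref{eq:product} is always injective.
\item Let $q\geq3$, let $Y$ be as in Theorem~\ref{thm:counter}, and let $\Lambda$ be trivial.
Then \eqref{eq:product} annihilates every class which maps to zero in $\K_*^\Gamma(X)$.
Consequently,
\[
 \rho^\Gamma_{Z\times Y}(g_0\oplus g_Y)=\rho^\Gamma_{Z\times Y}(g_1\oplus g_Y)
\]
for all uniformly equivalent complete invariant metrics $g_0,g_1$ on a spin manifold $X$ such that $g_i$ and $g_i\oplus g_Y$ have upsc outside $Z$ and $Z\times Y$, respectively.
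\end{enumerate}
\end{restatable*}

Theorem~\ref{thm:counter} has several predecessors.
Dranishnikov, Ferry and Weinberger~\cite{DFW} constructed uniformly contractible manifolds whose index map is not integrally injective; these do not have bounded geometry.
Gromov~\cite{Gro00} proposed placing expanders inside uniformly contractible manifolds, and Higson, Lafforgue and Skandalis~\cite{HLS} used the projections associated to expanders against the Baum--Connes conjectures.
The closest work is the recent counterexample to the coarse Novikov conjecture by OpenAI~\cite{OAI}, which is a coarse disjoint union of finite graphs.
Two of our ingredients appear there: graphs whose fibres are congruence quotients of growing level, and the homomorphism of Roe algebras obtained by averaging over these fibres.

What is new here is that such a graph can be built over a uniformly contractible manifold and at the same time be placed inside that manifold, so that the class which is killed is the fundamental class.
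This cannot be done in one step.
Making room for the graph creates large, nearly Euclidean regions, and these must in turn be covered by the graph.
We therefore repeat the operation indefinitely with uniform bounds, and we prove that uniform contractibility survives.

Two questions remain open.
Our example is not constructed as a covering of a closed manifold, so we do not decide whether \eqref{eq:product} is injective for the universal covering of every closed aspherical spin manifold.
We also do not know whether the hypothesis of Theorem~\ref{thm:injective} is necessary.

\section{Prerequisites}
\subsection{Localization algebras and products}
We use the conventions of \cite[Sections~2 and~3]{Zei}.
Actions on spaces are free, proper and isometric, and tensor products of $\Cs$-algebras are maximal.
The Roe algebra $\Cs(X)^\Gamma$ is the operator norm closure of the invariant, locally compact operators of finite propagation on an ample module $\cH_X$.
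The localization algebra $\Cs_L(X)^\Gamma$ is generated by the bounded, uniformly continuous paths $[1,\infty)\to\Cs(X)^\Gamma$ whose propagation is finite and tends to zero.
By piecewise linear approximation, paths of uniformly bounded propagation are dense in it.
The ideal $\Cs_{L,Z}(X)^\Gamma$ consists of the paths $L$ with $L(1)\in\Cs(Z\subset X)^\Gamma$.
The latter algebra has the same $\K$-theory as $\Cs(Z)^\Gamma$ \cite[Lemma~3.7]{Zei}.

The product $\boxtimes$ is the external product in $\K$-theory followed by the homomorphism $\mathrm t$ which takes pointwise tensor products of paths.
We regard $[Y]$ as an element of $\K_q(\Cs_L(Y)^\Lambda)$ and write $\Ind=(\operatorname{ev}_1)_*$ for the coarse index.

Let $J$ be the algebra of bounded, uniformly continuous paths of compact operators on $\cH_Y\otimes\ell^2$, and let $J_0$ be the contractible ideal of paths which tend to zero.
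Then $\K_*(J/J_0)\cong\K_*(J)\cong\K_*(\cpt)$.
The homomorphism
\begin{equation}\label{eq:pairing}
 \gamma\colon\Cs_L(Y)\otimes C_0(Y,\cpt)\to J/J_0,\qquad L\otimes a\mapsto[La],
\end{equation}
induces the usual pairing $\langle\cdot,\cdot\rangle\colon\K_q(Y)\otimes\K_{-q}(C_0(Y))\to\Z$; see \cite[Chapter~9]{WY}.
Equivariant classes are paired by first forgetting the action.

Finally, a coarse map which factors through a flasque space, such as $X\times\N$, induces zero on the $\K$-theory of Roe algebras \cite[Section~6.3]{Zei}.

\subsection{Metrics of bounded curvature}\label{sub:bounded}
Call a complete Riemannian metric \emph{normalized} if $|{\sec}|\leq1$ and its injectivity radius is at least $1$.
We use three standard facts, in which all bounds depend only on the dimension and the stated data.
\begin{enumerate}[(a)]
\item A bound on $|{\sec}|$ and a positive lower bound on the volume of unit balls give a positive lower bound on the injectivity radius~\cite{CGT}.
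\item A normalized metric is $2$-bi-Lipschitz to a metric with uniform bounds on the injectivity radius and on all derivatives of the curvature (\cite[Theorem~1.12]{CFG} and (a)).
\item A sequence of complete pointed manifolds with uniform bounds as in (b) has a subsequence which converges smoothly in the pointed Cheeger--Gromov sense~\cite{Ham}.
\end{enumerate}

\subsection{Expanders}\label{sub:expanders}
Graphs may have loops and multiple edges.
Given $m$, choose a free subgroup $F\subset\SL_2(\Z)$ with basis $a,b,s_1,\dots,s_m$.
The subgroup $\langle a,b\rangle$ is Zariski dense.
By Bourgain and Gamburd~\cite{BG}, for every sufficiently large prime $p$ the Cayley graphs of
\[
 F_k:=\SL_2(\Z/p^k\Z),\qquad k\geq0,
\]
with respect to $a,b$ are connected, and their Laplacians have spectrum in $\{0\}\cup[c,\infty)$ for one constant $c>0$.
Note that $F_0$ is trivial and that the reductions $F_{k+1}\to F_k$ are surjective with kernels of order at most $p^3$.
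Each non-trivial element of $F$ is non-trivial in $F_k$ for large $k$.

\section{Asymptotically essential manifolds}
\subsection{Slant products with sequences}
We adapt the slant products of~\cite{EWZ} to sequences of compactly supported classes.
The use of such sequences goes back to Gromov and Lawson~\cite{GL}; compare also~\cite{HKRS}.

\begin{defi}\label{def:essential}
For a proper metric space $Y$, let $\cA(Y)$ be the $\Cs$-algebra of bounded sequences $(a_j)$ in $C_0(Y,\cpt)$ such that, for every $R>0$,
\[
 \lim_{j\to\infty}\,\sup_T\|[T\otimes1,a_j]\|=0.
\]
Here $T$ ranges over the contractions of propagation at most $R$ on all $Y$-modules.
For $\theta\in\K_{-q}(\cA(Y))$, let $\theta_j\in\K_{-q}(C_0(Y))$ be its image under the $j$-th evaluation.

A complete spin $q$-manifold $Y$ is \emph{asymptotically essential} if there is $\theta$ with $\langle[Y],\theta_j\rangle=\pm1$ for infinitely many $j$.
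In the rational version we only ask that infinitely many of these integers be non-zero.
\end{defi}

\begin{prop}\label{prop:slant}
Let $Y$ be a proper metric space, $y\in\K_q(\Cs_L(Y)^\Lambda)$ and $\theta\in\K_{-q}(\cA(Y))$.
Put $d_j=\langle y,\theta_j\rangle$.
If $x\in\Str^\Gamma_*(X;Z)$ satisfies $x\boxtimes y=0$, then $d_jx=0$ for all large $j$.
The same holds for $x\in\K_*(\Cs(X)^\Gamma)$ with $x\boxtimes\Ind(y)=0$.
\end{prop}
\begin{proof}
Forgetting the $\Lambda$-action is compatible with $\boxtimes$, so we may assume that $\Lambda$ is trivial.
For a $\Cs$-algebra $B$, write $B_\infty=\prod_jB/\bigoplus_jB$.
The map $\bigoplus\K_*(B)\to\K_*(\prod B)$ is injective, and hence $\K_*(B_\infty)=\K_*(\prod B)/\bigoplus\K_*(B)$.
A class in $\K_*(B_\infty)$ therefore has components in $\K_*(B)$, which are well defined up to changing finitely many.

Form $A=\Cs_{L,Z\times Y}(X\times Y)^\Gamma$ on $\cH_X\otimes\cH_Y$.
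Form $I=\Cs_{L,Z}(X)^\Gamma$ on $\cH_X\otimes\cH_Y\otimes\ell^2$, viewed as an $X$-module.
Let $L\in A$ and $(a_j)\in\cA(Y)$.
Since $a_j$ vanishes at infinity in $Y$ and takes compact values, the operators $L(t)a_j$ are locally compact over $X$.
Multiplication by $a_j$ affects neither invariance nor supports in $X$.
Thus $La_j\in I$.
Moreover, $\sup_t\|[L(t),a_j]\|\to0$, because paths of bounded propagation are dense.
We obtain a $*$-homomorphism
\[
 \mathrm m\colon A\otimes\cA(Y)\to I_\infty,\qquad L\otimes(a_j)\mapsto[(La_j)].
\]
The same formula defines $\mathrm m_Y\colon\Cs_L(Y)\otimes\cA(Y)\to J_\infty$.
After composing with $J_\infty\to(J/J_0)_\infty$, the map $\mathrm m_Y$ lifts to the homomorphism into $\prod J/J_0$ whose $j$-th component is \eqref{eq:pairing} applied to $L\otimes a_j$.
Hence $(\mathrm m_Y)_*(y\times\theta)$ has components $d_j$.
Lift this class to $w\in\K_0(\prod J)$.

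Pointwise tensor products define $\mathrm n\colon\Cs_{L,Z}(X)^\Gamma\otimes\prod J\to\prod I$.
This descends to a map $\bar{\mathrm n}$ on the quotients by the direct sums, and on elementary tensors one sees that
\[
 \mathrm m\circ(\mathrm t\otimes\id)=\bar{\mathrm n}\circ(\id\otimes\mathrm m_Y).
\]
So $\mathrm m_*((x\boxtimes y)\times\theta)$ is the image of $\mathrm n_*(x\times w)$.
The group $\K_0(J)$ is generated by a constant rank one projection, and tensoring with this projection induces the canonical isomorphism for the change of $X$-module.
Therefore the components of $\mathrm n_*(x\times w)$ are $d_jx$ for large $j$.
This proves the first claim.
For the second, evaluate all paths at $t=1$ and use that $\operatorname{ev}_1\colon J\to\cpt$ is a $\K$-theory isomorphism.
\end{proof}

\subsection{Examples}
Let $\beta\in\K_{-q}(C_0(S^q\setminus\{*\}))$ be the Bott generator.

\begin{lem}\label{lem:spheres}
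Let $Y$ be a proper metric space.
Let $f_j\colon Y\to S^q$ be maps which equal $*$ outside compact sets and whose Lipschitz constants tend to zero.
Then there is $\theta\in\K_{-q}(\cA(Y))$ with $\theta_j=f_j^*\beta$.
\end{lem}
\begin{proof}
Let $h\colon Y\to\R$ be bounded and $\varepsilon$-Lipschitz, and let $T$ be a contraction of propagation at most $R$.
Put $\delta=2\varepsilon R$ and $h'=\delta\lfloor h/\delta\rfloor$.
The operator $T$ is block tridiagonal with respect to the level sets of $h'$, so $\|[T,h']\|\leq2\delta$ and $\|[T,h]\|\leq4\delta$.
Lipschitz functions are dense in $C_0(S^q\setminus\{*\})$.
Hence $\varphi\mapsto((\varphi\circ f_j)\otimes e_{11})_j$ is a homomorphism to $\cA(Y)$.
Take $\theta$ to be the image of $\beta$.
\end{proof}

\begin{lem}\label{lem:higson}
A (rationally) Higson-essential spin manifold $Y$ of bounded geometry is (rationally) asymptotically essential in complex $\K$-theory.
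\end{lem}
\begin{proof}
By hypothesis, $[Y]$ is detected by the image $\mu^*\vartheta$ of a class $\vartheta$ under the coarse co-assembly map.
If $Y$ is compact, this is the class of a constant function, and a constant sequence will do.
Otherwise, let $\bar{\mathfrak c}Y$ be the algebra of bounded continuous functions $Y\to\cpt$ of vanishing variation, and put $\mathfrak cY=\bar{\mathfrak c}Y/C_0(Y,\cpt)$.
By \cite[Section~5]{EM} we may take $\vartheta\in\K_{1-q}(\mathfrak cY)$, with $\mu^*$ the boundary map of this extension.

Partition $Y$ into uniformly bounded Borel sets, each of which lies within distance $R$ of at most $n(R)$ sets of the partition.
Then a contraction of propagation at most $R$ is a sum of at most $2n(R)$ contractions with at most one non-zero block in each row and column.
It follows that $\cA(Y)$ contains every bounded sequence whose variation on $R$-balls tends to zero uniformly, for each $R$.

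Choose $1/j$-Lipschitz functions $u_j\colon Y\to[0,1]$ of compact support which equal $1$ on the $j$-ball about a base point.
Then $\varphi\otimes[b]\mapsto[(\varphi(u_j)b)_j]$ defines a homomorphism
\[
 C_0(0,1)\otimes\mathfrak cY\to\cA(Y)\Big/\bigoplus\nolimits_jC_0(Y,\cpt).
\]
It is the Connes--Higson asymptotic morphism of the extension, restricted to integer parameters, and this morphism induces the boundary map up to sign~\cite{CH}.
So the image of $\vartheta$ has components $\pm\mu^*\vartheta$.
It lifts to $\K_{-q}(\cA(Y))$, because the inclusion of the direct sum into $\cA(Y)$ is injective on $\K$-theory.
\end{proof}

\thmInjective
\begin{proof}
If $x\boxtimes[Y]=0$, then $x\boxtimes[Y\times\R^k]=(x\boxtimes[Y])\boxtimes[\R^k]=0$.
Apply Proposition~\ref{prop:slant} to $Y\times\R^k$.
The two sufficient conditions follow from Lemmas~\ref{lem:spheres} and~\ref{lem:higson}, since the fundamental class pairs with $f_j^*\beta$ to $\pm\deg f_j$.
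\end{proof}

The following manifold is a variant of the balloon space of~\cite{HKRS}.

\begin{ex}\label{ex:balloons}
Let $q\geq2$.
Join round $q$-spheres of radii $10,11,12,\dots$ in a chain by necks of bounded geometry and bounded size at their poles.
The resulting manifold $Y$ has bounded geometry.
It is hyperspherical, since it contains arbitrarily large round caps.

Collapsing the necks gives a continuous coarse equivalence to a chain $Y'$ of touching spheres.
Removing a ray through the touching points leaves a disjoint union of open $q$-cells, so $\K_q(Y')\cong\prod_\N\Z$ in complex $\K$-homology.
The inclusion of a single sphere into $Y'$ factors coarsely through a ray, so the index map vanishes on $\bigoplus_\N\Z$.
By Specker's theorem~\cite{Spe}, a homomorphism $\prod_\N\Z\to\Z$ which vanishes on $\bigoplus_\N\Z$ is zero.
Thus every homomorphism $\K_q(\Cs(Y))\to\Z$ annihilates $\Ind[Y]$.
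The pairing of $[Y]$ with a class from the stable Higson corona factors through such a homomorphism \cite[Section~6]{EM}.
So $Y$ is not rationally Higson-essential.

This also shows that the product map $\K_0(\Cs(\mathrm{pt}))\to\K_q(\Cs(Y))$, which is injective by Proposition~\ref{prop:slant}, does not split.
\end{ex}

\section{Flasqueness up to expanders}
In this section we isolate the property which makes the $\K$-theory of a Roe algebra vanish.
It says that the space can be pushed off to infinity if points are allowed to spread out over expanders.
A connected graph is identified with its vertex set, equipped with the path metric.

\begin{defi}\label{def:flasque}
Let $\cG$ be a connected graph of bounded valence whose vertices are partitioned into finite sets, called \emph{clouds}.
Let $Q$ be the quotient graph, whose vertices are the clouds.
A proper metric space $Y$ is \emph{flasque up to expanders} if there is such a graph with the following properties.
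\begin{enumerate}[(F1)]
\item Each cloud spans a connected subgraph whose Laplacian has spectrum in $\{0\}\cup[c,\infty)$, where $c>0$ does not depend on the cloud.
\item For distinct clouds $C,C'$, all vertices of $C$ have the same number $n_{CC'}$ of edges leading to $C'$.
\item There are coarse maps $j\colon Y\to\cG$ and $\iota\colon\cG\to Y$ such that $\iota\circ j$ is close to the identity and $j$ takes values in one-point clouds.
\item The map $\bar j\colon Y\to Q$ induced by $j$ extends from $Y\times\{0\}$ to a coarse map $Y\times\N\to Q$.
\end{enumerate}
\end{defi}

By (F2), the graph $Q$ also has bounded valence, and every path in $Q$ lifts to $\cG$ from any vertex of its initial cloud.
The first half of the next proof is the transfer through finite fibres of~\cite{OAI}, with an additional factor $X$.

\begin{prop}\label{prop:flasque}
If $Y$ is flasque up to expanders, then $\K_*(\Cs(X\times Y)^\Gamma)=0$ for all $X$ and $\Gamma$.
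\end{prop}
\begin{proof}
Define an isometry $W\colon\ell^2(Q)\to\ell^2(\cG)$ by $W\delta_C=|C|^{-1/2}\mathbf 1_C$.
By (F1), the projection $P=WW^*$ is a continuous function of the direct sum of the Laplacians of the clouds.
So $P$ lies in the uniform Roe algebra $\Cs_u(\cG)$.

The operators $\tau$ on $\ell^2(Q)$ with $W\tau W^*\in\Cs_u(\cG)$ form a $\Cs$-algebra $B$.
It contains $\ell^\infty(Q)$, since $WfW^*=\tilde fP$, where $\tilde f$ is the pull-back of $f$.
It also contains $W^*AW$, where $A$ is the adjacency operator of $\cG$.
By (F2), the entry of $W^*AW$ at distinct clouds $C,C'$ is $(n_{CC'}n_{C'C})^{1/2}$.
This is at least $1$ if they are adjacent, and zero otherwise.
Colour $Q$ with finitely many colours so that clouds at distance one or two have different colours.
Cutting down $W^*AW$ by pairs of colour classes and multiplying by bounded functions shows that $B$ contains all partial translations along edges.
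Hence $\Cs_u(Q)\subseteq B$.

We use the modules $\cH_X\otimes\ell^2(Q)\otimes\ell^2$ and $\cH_X\otimes\ell^2(\cG)\otimes\ell^2$.
A finite propagation element of $\Cs(X\times Q)^\Gamma$ is a finite sum of products $T\tau$, where $\tau$ is a partial translation of $Q$ and $T=\bigoplus_CT_C$ is a finite propagation element which is diagonal over $Q$.
Let $\tilde T$ be the diagonal operator over $\cG$ with entry $T_C$ at every vertex of $C$.
Then $\tilde T\in\Cs(X\times\cG)^\Gamma$ and $WT\tau W^*=\tilde T\cdot W\tau W^*$.
The second factor is a multiplier of this Roe algebra.
We thus obtain a homomorphism
\[
 \Ad_W\colon\Cs(X\times Q)^\Gamma\to\Cs(X\times\cG)^\Gamma .
\]

We may assume that $j$ is Borel.
Choose an isometry $V\colon\cH_Y\to\ell^2(\cG)\otimes\ell^2$ which maps the part of $\cH_Y$ over $j^{-1}(u)$ into $\delta_u\otimes\ell^2$ for each vertex $u$.
Since $j$ takes values in one-point clouds, $V=W(W^*V)$, and $W^*V$ is an isometry which covers $\bar j$.
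Therefore
\[
 (\id_X\times j)_*=(\Ad_W)_*\circ(\id_X\times\bar j)_* .
\]
By (F4), the map $\id_X\times\bar j$ factors through the flasque space $X\times Y\times\N$.
So $(\id_X\times j)_*=0$.
By (F3), this map has the left inverse $(\id_X\times\iota)_*$, and its domain must vanish.
\end{proof}

\section{A uniformly contractible manifold with vanishing coarse index}
We construct a sequence of normalized metrics $g_t$ on $\R^3$ and obtain $Y$ as a pointed limit.
Each $g_t$ comes with an embedded graph $E_t$.
To pass from $t$ to $t+1$, we add to $E_t$ a fine net of the whole manifold, unwrap the enlarged graph by one congruence level, and expand the metric everywhere except along the unwrapped graph.

\subsection{Rescaling away from a graph}
The point of the following lemma is that the new metric is again normalized, and that $L$ depends only on the valence.
This prevents the constants from deteriorating under iteration.

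\begin{lem}\label{lem:rescale}
For every $\Delta$ there is $L=L(\Delta)\geq1$, and for all $\Delta,D,\ell$ and $\eta>0$ there is $K\geq1$, with the following property.
Let $g$ be a normalized metric on $\R^3$, and let $E$ be a graph of valence at most $\Delta$ without isolated vertices.
Let $f\colon E\to\R^3$ send each edge to a path of length at most $\ell$, and send at most $D$ vertices into any unit ball.
Then there are a normalized metric $g'$, an embedding $E\subset\R^3$, and open sets $N(e)$ indexed by the edges, such that:
\begin{enumerate}[\upshape(i)]
\item $K^{-2}g\leq g'\leq K^2g$.
With respect to $g$, each vertex $v$ lies within $\eta$ of $f(v)$, and $N(e)$ lies in the $\eta$-neighbourhood of $f(e)$.
\item With respect to $g'$, edges have length at most $L$, distinct vertices have distance at least $1$, and $N(e)$ contains the $3$-neighbourhood of $e$.
\item $N(e)$ meets $N(e')$ only if $e$ and $e'$ have a common vertex.
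If $H\subseteq E$ is a finite tree with at least one edge, then $N(H):=\bigcup_{e\subseteq H}N(e)$ is homeomorphic to $\R^3$.
\item Every $g'$-ball of radius $3$ lies in some $N(e)$ or has $g$-diameter at most $\eta$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $r\geq100$ be an absolute constant, to be fixed in the last step.
Choose distinct unit vectors $\omega_1,\dots,\omega_\Delta\in\R^3$.
Choose $R=R(\Delta)\geq10r$ such that the closed $r$-neighbourhoods of the rays $\R_{\geq0}\,\omega_i$ are disjoint outside the ball of radius $R/2$.
Put $L=5R$.
We call a bound \emph{uniform} if it depends only on $\Delta,D,\ell,\eta$.
By Section~\ref{sub:bounded}(b), after changing $D,\ell,\eta$ by fixed factors, we may replace $g$ by a metric with uniform bounds on the injectivity radius and on all derivatives of the curvature.

\emph{Step 1: the embedding.}
By volume comparison there are a uniform $\delta\in(0,\eta/100)$ and $10\delta$-separated points $x_v$ within $\eta/4$ of $f(v)$.
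Using normal coordinates and a cut-off function, change $g$ on the balls $B(x_v,3\delta)$ to a metric $g_1$ which is Euclidean on $B(x_v,2\delta)$.
Assign distinct vectors $\omega_i$ to the ends of edges at $v$, and draw the radial segments of length $\delta$ from $x_v$ in these directions.

For each edge $e$, we join its two segments to a smooth arc in the $\eta/2$-neighbourhood of $f(e)$ which otherwise avoids all the balls $B(x_v,\delta)$.
We require the arcs to be embedded and disjoint except at their ends.
We also require uniform bounds on their lengths and on their first ten derivatives by arc length.
Finally, outside the balls $B(x_v,\delta/2)$, their normal tubes of some uniform radius $\delta'>0$ must be embedded and disjoint.

To see that this is possible, colour the edges with a uniformly bounded number of colours so that the $\eta$-neighbourhoods of $f(e)$ and $f(e')$ are disjoint for distinct edges of the same colour.
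We treat one colour at a time.
For a given edge, the obstacles are a bounded number of small separated balls and of arcs of earlier colours.
A suitable arc exists by general position, since the dimension is three.
Suppose that its bounds could not be chosen uniformly, given the bounds for the earlier colours.
Then there would be a sequence of local configurations requiring worse and worse bounds.
By Section~\ref{sub:bounded}(c) and Arzel\`a--Ascoli, a subsequence converges: the metrics smoothly, the earlier arcs in $C^1$, and the paths $f(e)$ uniformly.
The comparison maps can be taken to be isometries on the flat balls which respect the radial segments.
Choose an arc for the limit configuration by general position.
Transported back, it solves the problem for all late members of the subsequence with common bounds, which is a contradiction.
As the number of colours is bounded, the claim follows.

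\emph{Step 2: a flat neighbourhood.}
Choose a uniform $\mu>0$ with $\mu R\leq\delta/4$ and $\mu r\leq\delta'$.
Let $N(e)$ be the union of the normal tube of radius $\mu r$ around the arc $e$ and the balls of radius $\mu R$ at its ends.
By the choice of $R$, different tubes meet only inside these balls.
So (iii) holds: for a tree $H$, the set $N(H)$ consists of balls joined by solid cylinders in the pattern of $H$.

Fermi coordinates with respect to a parallel normal frame give each tube a flat product metric, which agrees with $g_1$ along the radial segments.
Together with $g_1$ on the balls, this defines a flat metric on $N=\bigcup_eN(e)$.
Multiply it by $\mu^{-2}$.
The balls now have radius $R$, the tubes have radius $r$, and the edges have length at least $8R$.
Compress the longitudinal coordinate of each tube, keeping it unchanged within distance $2R$ of the ends, so that the edge gets length $L$.
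The result is a flat metric $g^\flat$ on $N$.
It is uniformly bi-Lipschitz to $g$ and has uniformly bounded derivatives up to order five with respect to $g$.

Measure distances from $E$ with $g^\flat$.
Every point within $3r/4$ of $E$ is the centre of a Euclidean ball of radius $r/4$ in $N$.
Mollifying characteristic functions in these balls gives smooth functions $\chi,u\colon\R^3\to[0,1]$ as follows.
The function $\chi$ equals $1$ within $r/2$ of $E$ and is supported within $3r/4$ of $E$.
The function $u$ equals $1$ on $E$ and is supported within $r/8$ of $E$.
Their $k$-th derivatives are bounded by $c_kr^{-k}$, with \emph{absolute} constants $c_k$.
The metric $\tilde g=\chi g^\flat+(1-\chi)g$ is uniformly bi-Lipschitz to $g$ and has uniform bounds on curvature and injectivity radius.

\emph{Step 3: the expansion.}
For $\lambda\geq1$ put
\[
 g'=w^{-2}\tilde g,\qquad w=u+\lambda^{-1}(1-u)\in[\lambda^{-1},1].
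\]
Within $r/2$ of $E$ the metric $\tilde g$ is flat.
There the sectional curvature of $g'$ on the plane spanned by $\tilde g$-orthonormal vectors $e_1,e_2$ is
\[
 w\bigl(\nabla^2w(e_1,e_1)+\nabla^2w(e_2,e_2)\bigr)-|\nabla w|^2 .
\]
This is $O(r^{-2})$ with an absolute constant.
Let $z$ lie within $r/4$ of $E$.
For a small absolute $c>0$, the function $w$ is within a factor $2$ of $w(z)$ on the Euclidean ball of radius $c\,r\,w(z)$ about $z$.
So $z$ is the centre of a set which, in the metric $g'$, is $2$-bi-Lipschitz to a Euclidean ball of radius $cr$.
Near all other points $g'=\lambda^2\tilde g$ on a $\tilde g$-ball of radius $r/8$, and the same two conclusions hold once $\lambda$ exceeds a uniform bound.
By Section~\ref{sub:bounded}(a), applied to $r^{-2}g'$, the injectivity radius of $g'$ is at least an absolute multiple of $r$.
We now fix $r$ so large that $g'$ is normalized.

Property (i) holds for every uniform choice of $\lambda$.
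Property (ii) follows from $g'\geq\tilde g$, with equality on $E$.
A $g'$-ball of radius $3$ which meets the support of $u$ lies within $r/8+6$ of an edge $e$, and hence in $N(e)$.
Any other such ball has $\tilde g$-diameter at most $6/\lambda$.
This gives (iv) for a sufficiently large uniform $\lambda$.
\end{proof}

\subsection{The inductive construction}
Fix $\eta=1/100$.
There is an absolute bound on the number of $\eta$-separated points in a $3\eta$-ball of a normalized $3$-manifold.
Let $\Delta_0$ be this bound plus $6$.
Choose $F$ and $p$ as in Section~\ref{sub:expanders} with $m=2\Delta_0$.
Put $\Delta=p^3\Delta_0$ and $L=L(\Delta)$.

We will use graphs $P$ of the following kind.
Each vertex $v$ has a height $h(v)\in\N$.
Each edge $e$ is oriented, preserves the height or raises it by one, and has a label $s_e\in\{a,b,s_1,\dots,s_m\}$.
Distinct edges with a common vertex have distinct labels.
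If all heights are at most $t$, we define a graph $P\langle t\rangle$ with vertices
\[
 (v,\gamma),\qquad\gamma\in F_{t-h(v)} .
\]
For each edge $e$ of $P$ from $v$ to $v'$ and each $\gamma\in F_{t-h(v)}$, it has an edge $(e,\gamma)$ from $(v,\gamma)$ to $(v',\overline{\gamma s_e})$.
The bar denotes reduction to $F_{t-h(v')}$.
The \emph{age} of $(v,\gamma)$ is $t-h(v)$, and the age of an edge is that of its initial vertex.

We construct normalized metrics $g_t$ on $\R^3$ with distance functions $d_t$, graphs $Q_t^-\subseteq Q_t$ of the above kind with valence at most $\Delta_0$, and embeddings of
\[
 E_t:=Q_t^-\langle t\rangle
\]
in $\R^3$.
In the metric $g_t$, the vertices of $E_t$ will be $1$-separated and its edges will have length at most $L$.
We start with the Euclidean metric $g_0$ and $Q_0^-=\emptyset$.
Suppose that $g_t$, $Q_t^-$ and the embedding are given.
\begin{enumerate}[(1)]
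\item The vertices of $Q_t^-$ of height $t$ are the vertices of $E_t$ of age zero, so they are points of $\R^3$.
Extend them to a maximal $\eta$-separated set $V_t$ for $d_t$.
Form $Q_t$ from $Q_t^-$ by taking $V_t$ as the set of vertices of height $t$.
Join distinct points of $V_t$ at distance at most $3\eta$ by a \emph{horizontal} edge, and attach two loops labelled $a$ and $b$ at each point of $V_t$.
\item The graph $\hat E_t:=Q_t\langle t\rangle$ consists of $E_t$ and these new vertices and edges.
Extend the embedding of $E_t$ to a map $\iota_t\colon\hat E_t\to\R^3$, using shortest geodesics for the new horizontal edges and constant paths for the new loops.
\item Form $Q_{t+1}^-$ from $Q_t$ by adding, for each $v\in V_t$, a vertex $v^+$ of height $t+1$ and a \emph{vertical} edge from $v$ to $v^+$.
Define $\pi\colon E_{t+1}\to\hat E_t$ by reducing all group coordinates by one level and collapsing the edges over each new vertical edge to the point $v$.
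\item Apply Lemma~\ref{lem:rescale} to $g_t$ and $f=\iota_t\circ\pi$.
This gives $g_{t+1}$, the embedding of $E_{t+1}$, and the sets $N(e)$ for its edges.
\end{enumerate}
Horizontal edges are oriented arbitrarily.
Horizontal and vertical edges are labelled greedily by the $s_i$, which is possible because $m=2\Delta_0$.
In step (4) the valence is at most $\Delta$, and we may take $\ell=L$.
A unit ball contains a bounded number of vertices of $\hat E_t$, and each has at most $p^3+1$ preimages under $\pi$.
So $D$, and therefore $K$, does not depend on $t$.

All edges of $E_t$ have age at least one.
We call an edge \emph{old} if its age is at least two.
If $e$ is old, then $\pi(e)$ is an edge of $E_{t-1}$ whose age is one less.
Otherwise $\iota_{t-1}\pi(e)$ has $d_{t-1}$-diameter at most $3\eta$.

\subsection{Uniform contractibility}
A \emph{cell of time $t$} is an open unit ball of $g_t$, or the open $1$-neighbourhood $U_t(e)$ of an edge $e$ of $E_t$ in the metric $g_t$.
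It is connected and has $d_t$-diameter at most $L+2$.
A cell is \emph{old} if it is $U_t(e)$ for an old edge $e$.

\begin{lem}\label{lem:cells}
Let $t\geq1$.
\begin{enumerate}[\upshape(i)]
\item If $e$ is old, then $U_t(e)\subseteq U_{t-1}(\pi e)$.
If $e$ is not old, then $U_t(e)$ lies in a unit ball of $g_{t-1}$.
\item If two cells of time $t$ meet and are not both old, then their union lies in one cell of time $t-1$.
\end{enumerate}
In particular, every cell of time $t$ lies in a cell of time $t-1$.
\end{lem}
\begin{proof}
Use Lemma~\ref{lem:rescale} and measure with $d_{t-1}$.
The set $N(e)\supseteq U_t(e)$ lies within $\eta$ of $\pi(e)$ if $e$ is old, and it has diameter at most $5\eta$ otherwise.
This proves (i).

If one of the two cells in (ii) is a ball, their union lies in a $g_t$-ball of radius $3$ or in the $3$-neighbourhood of an edge for $g_t$.
So it lies in some $N(e)$ or has diameter at most $\eta$.
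If both cells belong to edges, one of them has diameter at most $5\eta$.
In every case the union has diameter at most $10\eta$ or lies within $6\eta$ of an edge of $E_{t-1}$.
\end{proof}

\begin{lem}\label{lem:trees}
For every $n\geq1$ there is $k(n)$ with the following property.
If $H\subseteq E_t$ is a connected subgraph with at most $n$ edges, all of age at least $k(n)$, then $\pi^i(H)\subseteq E_{t-i}$ is a tree for some $i<k(n)$.
\end{lem}
\begin{proof}
Choose $k_0>n$ such that no non-trivial element of $F$ of word length at most $n$ becomes trivial in $F_{k_0}$.
Suppose that the least age $k$ of a vertex of $H$ is at least $k_0$.
All ages in $H$ lie between $k$ and $k+n$.

Let $\tilde Q$ be the covering of $Q_t$ with vertices $(v,\gamma)$, $\gamma\in F_k$, and edges from $(v,\gamma)$ to $(v',\gamma s_e)$.
A cycle in $\tilde Q$ projects to a closed path in $Q_t$ without backtracking.
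Its labels spell a non-empty reduced word which is trivial in $F_k$.
Hence $\tilde Q$ has no cycle of length at most $n$.
Reducing all coordinates to $F_k$ therefore maps $H$ onto a tree in $\tilde Q$.
The map $\pi^n|_H$ reduces each coordinate to a level at most $k$, so it factors through this tree.

It follows that $H$ is a tree if $\pi^n$ is injective on $H$.
Otherwise, the total number of vertices and edges of $\pi^n(H)$ is smaller than that of $H$.
This number is at most $2n+1$, so we reach a tree after at most $2n+1$ repetitions.
Thus $k(n)=k_0+(2n+1)n+1$ works.
\end{proof}

\begin{prop}\label{prop:contractible}
For every $r>0$ there is $r'$ such that, for all $T$, each $r$-ball $B$ of $(\R^3,g_T)$ lies in an open set of $d_T$-diameter at most $r'$ which is homeomorphic to $\R^3$.
\end{prop}
\begin{proof}
The metrics $g_t$ and $g_T$ are $K^{T-t}$-bi-Lipschitz.
So it suffices to find a time $t$ and an open $3$-cell containing $B$ such that $T-t$ and the $d_t$-diameter of this set are bounded in terms of $r$.

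By volume comparison, $B$ is covered by a family $\cU_T$ of at most $n=n(r)$ unit balls with connected union.
Going backwards in time, we construct families $\cU_t$ of cells of time $t$ whose unions are connected and contain $B$.
If we reach $t=0$, we stop, because $B$ then lies in a Euclidean ball of radius $2n$.
For $t\geq1$ there are three cases, in each of which we use Lemma~\ref{lem:cells}.
\begin{enumerate}[(a)]
\item The family $\cU_t$ consists of a single cell which is not old.
Then $B$ lies in a unit ball of $g_t$ or of $g_{t-1}$.
These metrics are normalized, so this ball is homeomorphic to $\R^3$, and we stop.
\item The family $\cU_t$ has at least two members, and they are not all old.
By connectedness, a member which is not old meets another member.
Replace these two by one cell of time $t-1$, and enlarge each remaining member to a cell of time $t-1$.
\item All members of $\cU_t$ are old.
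Replace each $U_t(e)$ by $U_{t-1}(\pi e)$.
\end{enumerate}
Case (b) lowers the cardinality, so it occurs fewer than $n$ times.
Within $(n+1)(k(n)+1)$ steps, we therefore either stop or encounter case (c) $k(n)$ times in a row.
Suppose that such a run begins at time $t$.
Then the members of $\cU_t$ belong to edges of age greater than $k(n)$.
By Lemma~\ref{lem:rescale}(iii), these edges form a connected subgraph $H$.
By Lemma~\ref{lem:trees}, $\pi^i(H)$ is a tree for some $i<k(n)$.
Now $B\subseteq N(\pi^iH)$.
This set is homeomorphic to $\R^3$ and has $d_{t-i}$-diameter at most $nK(L+1)$.
\end{proof}

\subsection{Passing to the limit}
Fix $T$.
The \emph{clouds} of $\hat E_T$ are the sets $\{v\}\times F_{T-h(v)}$, where $v$ is a vertex of $Q_T$.
The edges within a cloud come from the two loops at $v$, so they form the Cayley graph of $F_{T-h(v)}$ with respect to $a,b$.
The edges between two adjacent clouds form the graph of a surjective map whose fibres all have the same size.
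Thus (F1) and (F2) hold uniformly in $T$, and the quotient graph is $Q_T$ up to loops.

For $z\in\R^3$ and $0\leq k\leq T$, let $p_k(z)\in V_{T-k}$ be a nearest point to $z$ with respect to $d_{T-k}$.
It labels a cloud of age $k$.

\begin{lem}\label{lem:homotopy}
There is a constant $C$, independent of $T$ and $k$, such that
\[
 d_{Q_T}(p_k(z),p_k(z'))\leq C\ \text{ if }d_T(z,z')<1,\qquad
 d_{Q_T}(p_k(z),p_{k+1}(z))\leq C\ \text{ if }k<T .
\]
\end{lem}
\begin{proof}
Two points of $V_t$ at $d_t$-distance $d$ are joined by a path of at most $d/\eta+1$ horizontal edges.
If $d_T(z,z')<1$, then $z$ and $z'$ lie in a common cell of time $T$.
By Lemma~\ref{lem:cells} they lie in a common cell of every earlier time.
So $d_{T-k}(z,z')\leq L+2$, which gives the first bound.

For the second, put $t=T-k-1$ and $v=p_{k+1}(z)\in V_t$.
The point $v^+\in V_{t+1}$ is adjacent to $v$ in $Q_T$ and satisfies $d_t(v^+,z)\leq2\eta$.
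Hence $d_{t+1}(v^+,p_k(z))\leq2\eta K+\eta$.
\end{proof}

\thmCounter
\begin{proof}
Let $q=3$ first.
Replace each $g_T$ by a $2$-bi-Lipschitz metric $g_T'$ as in Section~\ref{sub:bounded}(b).
A subsequence of the pointed manifolds $(\R^3,g_T',0)$ converges smoothly to a complete manifold $Y$ of bounded geometry.
Transporting the sets of Proposition~\ref{prop:contractible} by the comparison diffeomorphisms shows that every $r$-ball of $Y$ lies in an open $3$-cell whose diameter is bounded in terms of $r$.
So $Y$ is uniformly contractible, and it is a monotone union of open $3$-cells.
By Brown's theorem~\cite{Bro}, $Y$ is homeomorphic to $\R^3$.
It is then diffeomorphic to $\R^3$, by the uniqueness of smooth structures in dimension three.

We show that $Y$ is flasque up to expanders.
Fix a non-principal ultrafilter on the subsequence, so that $Y$ is the pointed ultralimit of the spaces $(\R^3,g_T',0)$.
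Consider sequences $(u_T)$ of vertices $u_T\in\hat E_T$ which have bounded age and bounded distance from $0$.
Identify two such sequences if they agree on a set in the ultrafilter.
These classes are the vertices of a graph $\cG$, whose edges, clouds and ages are defined in the same way.
The graphs $\hat E_T$ have valence at most $\Delta$.
The number of their vertices in a ball of given radius is bounded independently of $T$, and a cloud of age $k$ has $|F_k|$ elements.
So $\cG$ has bounded valence and satisfies (F1) and (F2).
The maps $\iota_T$ induce a proper map $\iota\colon\cG\to Y$ which sends adjacent vertices to points at distance at most $2L$.

Represent each $z\in Y$ by a sequence $(z_T)$.
By Lemma~\ref{lem:homotopy} and path lifting, the cloud $p_k(z_T)$ contains a vertex within $g'_T$-distance $2(LCk+1)$ of $z_T$.
So these clouds define a cloud $p(z,k)$ of $\cG$ of age $k$.
Put $j(z)=p(z,0)$, which is a one-point cloud.
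Then $\iota\circ j$ is close to the identity.

Since $Y$ is geodesic, Lemma~\ref{lem:homotopy} shows that $p\colon Y\times\N\to Q$ is Lipschitz at large scales.
By path lifting, so is $j\colon Y\to\cG$.
A cloud $p(z,k)$ determines $k$, and it determines $z$ up to a bounded set.
So both maps are proper.
After replacing $\cG$ by the component which contains $j(Y)$, conditions (F3) and (F4) hold.
Proposition~\ref{prop:flasque} now gives the vanishing of $\K$-theory.

For $q>3$, take $Y\times\R^{q-3}$ and absorb the Euclidean factor into $X$.

Finally, $\Ind[Y\times\R^k]=0$ for all $k\geq0$.
Apply the second part of Proposition~\ref{prop:slant} to the generator of $\K_0(\Cs(\mathrm{pt}))$.
It shows that no $Y\times\R^k$ is rationally asymptotically essential.
By Lemma~\ref{lem:spheres}, no $Y\times\R^k$ is rationally hyperspherical.
\end{proof}

\section{Geometric applications}
\subsection{Products with uniformly contractible manifolds}
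The next lemma is presumably known; see~\cite{Gut} for closely related results on closed surfaces.

\begin{lem}\label{lem:surfaces}
A complete, uniformly contractible surface $Y$ is hyperspherical.
\end{lem}
\begin{proof}
The surface is contractible, hence orientable and non-compact.
Fix $R>0$.
Choose $\ell$ so large that every $4R$-ball is null-homotopic in the concentric ball of radius $\ell-1$.
Let $\sigma\colon[-\ell,\ell]\to Y$ be a minimizing geodesic of unit speed, and put $B=B(\sigma(0),4R)$.
Loops in $B$ contract without meeting the endpoints of $\sigma$, so their intersection number with $\sigma$ is even.
Thus there is a locally constant sign on $B\setminus\sigma$ which changes across $\sigma$.

Let $v$ be the distance to $\sigma$ multiplied by this sign, and let $u=d(\sigma(-\ell),\cdot)-\ell$.
Both functions are locally $1$-Lipschitz on $B$.
Suppose that $|u(z)|,|v(z)|\leq s$, and let $\sigma(\tau)$ be a point of $\sigma$ nearest to $z$.
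Then $|\tau|=|u(\sigma(\tau))|\leq2s$, so $d(z,\sigma(0))\leq3s$.
Hence $\Phi=(u,v)\colon B\to\R^2$ satisfies $|\Phi(z)|\geq d(z,\sigma(0))/3$.
Its only zero is $\sigma(0)$, where it is a local diffeomorphism.
Compose $\Phi$ with a map to $S^2$ which collapses the complement of the $R$-disc, and extend by a constant.
The result has degree $\pm1$ and Lipschitz constant $O(1/R)$.
A reflection corrects the sign if necessary.
\end{proof}

\corThreshold
\begin{proof}
Part (i) follows from Theorem~\ref{thm:injective} and Lemma~\ref{lem:surfaces}, since the point and the line are stably hyperspherical.

For (ii), consider the extension
\[
 0\to\Cs_{L,\emptyset}(X\times Y)^\Gamma\to\Cs_{L,Z\times Y}(X\times Y)^\Gamma\to\Cs(Z\times Y\subset X\times Y)^\Gamma\to0 .
\]
By Theorem~\ref{thm:counter}, applied to the space $Z$, the quotient has vanishing $\K$-theory.
This also holds for $Z=X$.
Comparing the two extensions shows that
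\[
 \Str^\Gamma_*(X\times Y;Z\times Y)\to\K^\Gamma_*(X\times Y)
\]
is an isomorphism.
It takes $x\boxtimes[Y]$ to $\bar x\boxtimes[Y]$, where $\bar x$ is the image of $x$ in $\K_*^\Gamma(X)$.
This proves the first assertion.
The classes $\rho_Z^\Gamma(g_0)$ and $\rho_Z^\Gamma(g_1)$ both map to $[X]$, so the second assertion follows from the product formula.
\end{proof}

Part (ii) does give non-injectivity.
There are closed spin manifolds $M$ with two metrics of positive scalar curvature whose lifts to $X=\widetilde M$ have different $\rho$-invariants; see for instance~\cite{XY}.
Since $Y$ has bounded curvature, both product metrics on $X\times Y$ have upsc once $g_Y$ is multiplied by a large constant.
Their $\rho$-invariants then agree.

\subsection{Products of closed manifolds}
Recall from \cite[Section~6.2]{Zei} that the universal structure group of $\Gamma$ is the colimit of the groups $\Str_*^\Gamma(X;\emptyset)$ over the cocompact subsets $X\subseteq\mathrm E\Gamma$.
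The invariant $\rho^u(g)$ is the image in this colimit of the $\rho$-invariant of the lifted metric.

\corClosed
\begin{proof}
Equality of the two invariants would persist after a further product with a flat torus.
So we may assume that $\widetilde N$ is hyperspherical.
Put $\Lambda=\pi_1N$ and $q=\dim N$, and suppose that the invariants agree.

Products of cocompact subcomplexes are cofinal among the cocompact subsets of $\mathrm E\Gamma\times\mathrm E\Lambda$.
By the product formula, there are cocompact subcomplexes $X\subseteq\mathrm E\Gamma$ and $Y\subseteq\mathrm E\Lambda$, with $Y$ connected, such that
\[
 x\boxtimes\tilde v_*[\widetilde N]=0\in\Str_*^{\Gamma\times\Lambda}(X\times Y;\emptyset).
\]
Here $x\in\Str_*^\Gamma(X;\emptyset)$ represents $\rho^{u_0}(g_0)-\rho^{u_1}(g_1)$, and $\tilde v\colon\widetilde N\to Y$ is a lift of $v$.

Give $Y$ an invariant length metric.
Choose a point $n_0\in\widetilde N$ and a compactly supported Lipschitz function $\varphi\geq0$ on $Y$ whose translates sum to $1$.
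Let $f\colon\widetilde N\to S^q$ be an $\varepsilon$-Lipschitz map of degree one which equals $*$ outside a compact set.
For small $\varepsilon$, the radial projection of
\[
 z\mapsto\sum_{\lambda\in\Lambda}\varphi(\lambda^{-1}z)f(\lambda n_0)\in\R^{q+1}
\]
is an $O(\varepsilon)$-Lipschitz map $f'\colon Y\to S^q$ which equals $*$ outside a compact set.
The composition $f'\circ\tilde v$ is $O(\varepsilon)$-close to $f$, so it has degree one.
Letting $\varepsilon\to0$, Lemma~\ref{lem:spheres} gives a class $\theta$ with $\langle\tilde v_*[\widetilde N],\theta_j\rangle=\pm1$ for all $j$.
Proposition~\ref{prop:slant} then yields $x=0$, contrary to the assumption.
\end{proof}

\end{document}
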